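\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\DeclareMathOperator{\lcm}{lcm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{problem}{Problem}
\newtheorem{conjecture}{Conjecture}

\begin{document}
\title[Prime factors of $ab+1$]{Prime factors of shifted products -- a linear bound and the case of two primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
How many primes must divide the numbers $ab+1$, when $a$ and $b$ run through
two sets of $N$ positive integers? We show that there are more than $N/9$,
improving a logarithmic bound of Gy\H{o}ry, S\'ark\"ozy and Stewart from 1996.
The same bound holds for the multiplicative rank of these numbers, and there it
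is optimal up to the constant. We also prove the conjecture of Szalay and
Ziegler from 2013 that there is no $S$-Diophantine quadruple when $S$ consists
of two primes.
\end{abstract}

\maketitle

\section{Introduction}

Gy\H{o}ry, S\'ark\"ozy and Stewart \cite{GSS} proved that the shifted products
$ab+1$ of two large sets cannot all be composed of a few primes. Write
$\omega(n)$ for the number of distinct prime factors of $n$, and let $A,B$ be
finite subsets of $\N=\{1,2,3,\ldots\}$ with $|A|\geq|B|\geq2$. Their theorem
states that
\begin{equation}\label{eq:GSS}
  \omega\Big(\prod_{a\in A,\,b\in B}(ab+1)\Big)\gg\log|A|.
\end{equation}

For a set $S$ of primes, a tuple $(a_1,\ldots,a_m)$ of distinct positive
integers is called \emph{$S$-Diophantine} if all prime factors of $a_ia_j+1$
lie in $S$ whenever $i\neq j$. Following Szalay and Ziegler \cite{SZ1}, let
$s(k)$ be the least $m$ such that no set $S$ of $k$ primes admits an
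$S$-Diophantine $m$-tuple. The work \cite{GSS} gives $s(k)<\exp(Ck)$ with an
absolute constant $C$. Ziegler \cite{Z2} remarks that the logarithmic bound
appears to be far from the truth. The following problem and conjecture come from
\cite{SZ1}; see also \cite[Problem 1 and Conjecture 1]{Z1}.

\begin{problem}\label{prob:size}
Estimate the largest possible length of an $S$-Diophantine tuple in terms of $S$.
\end{problem}

\begin{conjecture}[Szalay and Ziegler, 2013]\label{conj:SZ}
If $p$ and $q$ are distinct primes, then there is no $\{p,q\}$-Diophantine
quadruple.
\end{conjecture}

We replace the exponential bound in Problem \ref{prob:size} by a linear one, and
we prove Conjecture \ref{conj:SZ}.

The \emph{rank} of a finite family of positive integers is the rank of the
subgroup of $\Q^\times$ that it generates. It equals the largest number of
multiplicatively independent members of the family, and it is at most the
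number of primes dividing their product. Our first theorem finds large rank
even with one of the two factors held fixed.

\begin{theorem}\label{thm:rank}
Let $N\geq2$, and let $A,B\subseteq\N$ have $N$ elements each. After
interchanging $A$ and $B$ if necessary, there is an element $b\in B$ such that
the numbers
\begin{equation*}
  ab+1\qquad(a\in A,\ a<b)
\end{equation*}
have rank greater than $N/9$.
\end{theorem}

The sets $A$ and $B$ may coincide, and nothing is assumed about the size of
their elements. Passing from ranks to primes gives the following.

\begin{corollary}\label{cor:omega}
Let $A,B\subseteq\N$ be finite with $N:=\min\{|A|,|B|\}\geq2$. Then
\begin{equation*}
  \omega\Big(\prod_{a\in A,\,b\in B,\,a\neq b}(ab+1)\Big)>\frac N9,
\end{equation*}
and some factor $ab+1$ has a prime divisor of size at least
$(1/9+o(1))N\log N$ as $N\to\infty$. Moreover, $s(k)\leq 9k$ for all $k\in\N$.
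\end{corollary}

Theorem \ref{thm:rank} is optimal up to the constant in two respects. The rank of
\emph{all} numbers $ab+1$ can be less than $2N$. Also, the number of primes
dividing $\prod_{a\in A}(ab+1)$ can be less than $2N$ for every $b\in B$. We do
not determine the order of magnitude of $s(k)$ itself, for which we have only
$\sqrt{k\log k}\ll s(k)\leq9k$. For two primes, however, we obtain the exact
answer.

\begin{theorem}\label{thm:two}
Let $a<b<c<d$ be positive integers. Then
\begin{equation*}
  (ab+1)(ac+1)(ad+1)(bc+1)(bd+1)(cd+1)
\end{equation*}
has at least three distinct prime factors. Hence Conjecture \ref{conj:SZ} is
true, and $s(2)=4$.
\end{theorem}

Conjecture \ref{conj:SZ} was known in a number of cases. Szalay and Ziegler
proved it for $p\equiv q\equiv3\bmod4$ in \cite{SZ2}, and for $p,q<10^5$ in
\cite{SZ3}. In \cite{SZ1} they treated large primes of comparable logarithmic
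size under a Wieferich-type condition. Ziegler \cite{Z1} settled the cases
$p\in\{2,3\}$, and the case where $p<q$, $p\equiv3\bmod4$ and $(p,q)$ is not a
Wieferich pair. His proofs use linear forms in logarithms and a computer search.
Our proof needs neither. For each fixed finite $S$ there are only finitely many
$S$-Diophantine triples, by theorems of Corvaja and Zannier \cite{CZ} and of
Hern\'andez and Luca \cite{HL}.

The bound \eqref{eq:GSS} is the analogue of a theorem of Erd\H{o}s and Tur\'an
\cite{ET} on the sums $a+b$. Erd\H{o}s's conjecture that the logarithm in their
theorem can be replaced by a faster growing function was proved in 2026 by the
AI system GPT-6 Astra, as reported by Adamczewski and Bloom
\cite[Problem 126]{AB}. To our knowledge, the best bound for sums has order
$N^{1/2}$. It rests on the positivity of quadratic forms that count congruences
modulo prime powers. Our proof of Theorem \ref{thm:rank} uses positivity of the
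same kind, which goes back to Gallagher's larger sieve \cite{Gal}, but it uses no
result of these papers.

The linear bound comes from a feature of shifted products that sums do not
share: $\log(ab+1)$ exceeds $\log a+\log b$, while $\log|a-a'|$ is less than the
larger of $\log a$ and $\log a'$. To exploit this for elements of very different
sizes, we compare small $a$ with large $b$ and give $b$ the weight $1/\log b$.

The paper is organised as follows. Section \ref{sec:lcm} converts a bound for the
rank into a bound for a least common multiple. In Section \ref{sec:count} we use
this to count the integers $b$ for which the numbers $ab+1$ have small rank, and
Theorem \ref{thm:rank} follows in Section \ref{sec:proofrank}. Section
\ref{sec:system} shows that a $\{p,q\}$-Diophantine quadruple must satisfy one
particular system of equations, which is ruled out in Section
\ref{sec:prooftwo}. Section \ref{sec:sharp} contains the examples behind our
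claims of optimality.

\section{Reduction to least common multiples}\label{sec:lcm}

We write $v_p$ for the $p$-adic valuation. The next statement is proved by
choosing a basis of maximal volume, as in Auerbach's lemma.

\begin{proposition}\label{prop:lcm}
Let $1\leq r\leq m$, and let $s_1,\ldots,s_m\in\N$ have rank at most $r$. Then
there is a set $I\subseteq\{1,\ldots,m\}$ with $|I|=r$ such that
$\lcm(s_1,\ldots,s_m)$ divides $\prod_{i\in I}s_i$.
\end{proposition}

\begin{proof}
The exponent vectors $\mathbf e_j:=(v_p(s_j))_p$ span a real vector space $V$ of
dimension at most $r$. If $V=0$, then all $s_j$ equal $1$ and any $I$ will do.
Otherwise, fix a determinant function on $V$. Among the bases of $V$ that
consist of vectors $\mathbf e_j$, choose one, say $(\mathbf e_i)_{i\in I_0}$,
whose determinant has the largest absolute value. By Cramer's rule, for every $j$
we have
\begin{equation*}
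  \mathbf e_j=\sum_{i\in I_0}c_{ij}\mathbf e_i\quad\text{ with }\quad|c_{ij}|\leq1.
\end{equation*}
All coordinates of the $\mathbf e_i$ are non-negative. Therefore
$v_p(s_j)\leq\sum_{i\in I_0}v_p(s_i)$ for all $j$ and $p$, and any set
$I\supseteq I_0$ of size $r$ has the required property.
\end{proof}

\section{Counting multipliers of small rank}\label{sec:count}

In this section we show that, for a given set $A$, few integers $b>\max A$ make
the rank of the numbers $ab+1$ small. The primes involved may vary with $b$.

\begin{proposition}\label{prop:count}
Let $A,B\subseteq\N$ have $m$ and $n\geq1$ elements, respectively, and assume
that $\max A<\min B$. Let $r$ be an integer with $1\leq r<m$. Suppose that for
each $b\in B$ the numbers $ab+1$ $(a\in A)$ have rank at most $r$. Then
\begin{equation*}
  2\Big(1-\frac rm\Big)^2\leq1+\frac rn.
\end{equation*}
\end{proposition}

\begin{corollary}\label{cor:count}
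Let $r\in\N$, and let $A\subseteq\N$ have $5r$ elements. Then there are fewer
than $4r$ integers $b>\max A$ for which the numbers $ab+1$ $(a\in A)$ have rank
at most $r$.
\end{corollary}

\begin{proof}
Otherwise Proposition \ref{prop:count} applies with $m=5r$ and $n=4r$, and gives
the false inequality $32/25\leq5/4$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:count}}
Put $Y:=\min B$, so that $Y\geq3$, and let $\log_Y$ denote the logarithm to base
$Y$. Let $\Omega$ be the set of pairs $(e,c)$, where $e>1$ is a prime power and
$c\in\Z/e\Z$. For finitely supported real functions on $\Omega$ we use the inner
product
\begin{equation*}
  \langle f_1,f_2\rangle:=\frac1{\log Y}\sum_{(e,c)\in\Omega}\Lambda(e)f_1(e,c)f_2(e,c),
\end{equation*}
where $\Lambda$ is the von Mangoldt function. Let $R(e,c)$ be the number of
$a\in A$ with $a\equiv c\bmod e$, and for $b\in B$ let $L_b$ be the least common
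multiple of the numbers $ab+1$ $(a\in A)$. Define
\begin{align*}
  F(e,c)&:=\max\{R(e,c)-1,0\},\\
  G_b(e,c)&:=
  \begin{cases}
    1&\text{ if }e\mid L_b\text{ and }cb+1\equiv0\bmod e,\\
    0&\text{ otherwise.}
  \end{cases}
\end{align*}
These functions have finite support, since $F(e,c)\neq0$ forces $e<\max A$.

\begin{lemma}\label{lem:gram}
For distinct $b,b'\in B$ we have
\begin{align}
  \|F\|^2&\leq\sum_{\substack{a,a'\in A\\a\neq a'}}\log_Y|a-a'|,\label{eq:FF}\\
  \langle F,G_b\rangle&=\sum_{a\in A}\log_Y(ab+1)-\log_YL_b,\label{eq:FG}\\
  \|G_b\|^2&=\log_YL_b,\label{eq:GG}\\
  \langle G_b,G_{b'}\rangle&\leq\log_Y|b-b'|.\label{eq:GGprime}
\end{align}
\end{lemma}

\begin{proof}
We use the identity $\sum_{e\mid s}\Lambda(e)=\log s$ for $s\in\N$ throughout.
We have $F^2\leq R(R-1)$. For fixed $e$, the sum of $R(e,c)(R(e,c)-1)$ over $c$
counts the ordered pairs $a\neq a'$ with $e\mid a-a'$. This gives \eqref{eq:FF}.

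A prime power $e$ divides $L_b$ if and only if it divides $ab+1$ for some
$a\in A$. In that case $b$ is invertible modulo $e$, so there is exactly one
class $c$ with $G_b(e,c)=1$. This gives \eqref{eq:GG}. For this class,
\begin{equation*}
  F(e,c)=\#\{a\in A\ :\ e\mid ab+1\}-1.
\end{equation*}
Multiplying by $\Lambda(e)$ and summing over $e\mid L_b$ gives \eqref{eq:FG}.

Finally, if $G_b(e,c)=G_{b'}(e,c)=1$, then $c$ is invertible modulo $e$ and
$cb\equiv cb'\bmod e$, so that $e\mid b-b'$. For each $e$ this happens for at
most one $c$, and \eqref{eq:GGprime} follows.
\end{proof}

For $a\in A$ and $b\in B$ put
\begin{equation*}
  x_a:=\log_Ya\in[0,1),\qquad t_b:=\frac1{\log_Yb}\in(0,1].
\end{equation*}
Let $x$ be the mean of the $x_a$, and let $t>0$ be the mean of the $t_b$. Set
\begin{equation*}
  \kappa:=\frac rm,\qquad\lambda:=\frac rn,\qquad G:=\sum_{b\in B}t_bG_b.
\end{equation*}

\begin{lemma}\label{lem:three}
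We have
\begin{align}
  \|F\|^2&\leq m^2(2x-x^2),\label{eq:Fnorm}\\
  \|G\|^2&\leq n^2\big(2t(1+\lambda)-t^2\big),\label{eq:Gnorm}\\
  \langle F,G\rangle&\geq mn\big((x-\kappa)t+1-\kappa\big).\label{eq:pairing}
\end{align}
\end{lemma}

\begin{proof}
For $u,v\in[0,1]$ we have $0\leq\max\{u,v\}\leq u+v-uv$. Since
$|a-a'|<\max\{a,a'\}$, we get from \eqref{eq:FF} that
\begin{equation*}
  \|F\|^2\leq\sum_{a,a'\in A}(x_a+x_{a'}-x_ax_{a'})=m^2(2x-x^2).
\end{equation*}

By Proposition \ref{prop:lcm}, for each $b\in B$ there is a set $I_b\subseteq A$
with $|I_b|=r$ and
\begin{equation}\label{eq:Lb}
  L_b\leq\prod_{a\in I_b}(ab+1).
\end{equation}
As $a\leq Y-1$, each factor is at most $Yb$. Thus \eqref{eq:GG} gives
\begin{equation*}
  t_b^2\|G_b\|^2\leq t_b^2\,r\Big(1+\frac1{t_b}\Big)\leq2rt_b.
\end{equation*}
For $b\neq b'$, the bound \eqref{eq:GGprime} gives
\begin{equation*}
  t_bt_{b'}\langle G_b,G_{b'}\rangle
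  \leq t_bt_{b'}\max\Big\{\frac1{t_b},\frac1{t_{b'}}\Big\}
  =\max\{t_b,t_{b'}\}\leq t_b+t_{b'}-t_bt_{b'}.
\end{equation*}
Summing, we obtain $\|G\|^2\leq2rnt+n^2(2t-t^2)$, which is \eqref{eq:Gnorm}.

From \eqref{eq:FG} and \eqref{eq:Lb}, together with $ab+1>ab$ and $x_a<1$, we get
\begin{equation*}
  \langle F,G_b\rangle\geq\sum_{a\in A\smallsetminus I_b}\Big(x_a+\frac1{t_b}\Big)
  \geq mx-r+\frac{m-r}{t_b}.
\end{equation*}
Multiplying by $t_b$ and summing over $b\in B$ proves \eqref{eq:pairing}.
\end{proof}

Lemma \ref{lem:three} and the Cauchy--Schwarz inequality show that
\begin{equation*}
  (x-\kappa)t+1-\kappa\leq\sqrt{2x-x^2}\,\sqrt{2t(1+\lambda)-t^2}.
\end{equation*}
We add $(1-x)t$ to both sides and apply the Cauchy--Schwarz inequality once more,
now in the plane. Since $(1-x)^2+(2x-x^2)=1$, this yields
\begin{equation*}
  (1-\kappa)(1+t)\leq(1-x)t+\sqrt{2x-x^2}\,\sqrt{2t(1+\lambda)-t^2}
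  \leq\sqrt{2t(1+\lambda)}.
\end{equation*}
As $\kappa<1$, the left-hand side is at least $2(1-\kappa)\sqrt t$. Dividing by
$\sqrt t$ and squaring, we arrive at $2(1-\kappa)^2\leq1+\lambda$.\qed

\section{Proof of Theorem \ref{thm:rank}}\label{sec:proofrank}

Suppose first that $N<9$. We may assume that the largest element $b$ of $A\cup B$
lies in $B$. Since $N\geq2$, there is an $a\in A$ with $a<b$. The single number
$ab+1$ has rank $1>N/9$.

Now let $N\geq9$ and put $r:=\lfloor N/9\rfloor$. Let $A_0$ and $B_0$ consist of
the $5r$ smallest elements of $A$ and $B$, respectively. We may assume that
$\max A_0\leq\max B_0$. The set $B\smallsetminus B_0$ has at least $4r$ elements,
and all of them exceed $\max A_0$. By Corollary \ref{cor:count}, it contains an
element $b$ for which the numbers $ab+1$ $(a\in A_0)$ have rank at least
$r+1>N/9$.\qed

\subsection{Proof of Corollary \ref{cor:omega}}
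The first claim follows from Theorem \ref{thm:rank}, applied to $N$-element
subsets of $A$ and $B$. The second then follows from the prime number theorem.
Taking $A=B$ to be the set of entries of an $S$-Diophantine $N$-tuple, we get
$N<9|S|$, which is the third claim.\qed

\section{Reduction to a single system of equations}\label{sec:system}

Throughout this section and the next, $p$ and $q$ are distinct primes, and
$(a,b,c,d)$ is a $\{p,q\}$-Diophantine quadruple with $a<b<c<d$. Powers of $p$ and
$q$ are understood to have non-negative exponents.

\begin{proposition}\label{prop:system}
After interchanging $p$ and $q$ if necessary, there are $g\in\N$, powers
$P,P_1,P_2,P_3$ of $p$ and powers $Q,Q_1,Q_2$ of $q$ such that
\begin{equation}\label{eq:system}
\begin{aligned}
  ab+1&=gPP_1,&\qquad cd+1&=gPP_3,\\
  ac+1&=gQQ_1,&\qquad bd+1&=gQQ_2,\\
  ad+1&=gPQ,&\qquad bc+1&=gPQP_2.
\end{aligned}
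\end{equation}
Moreover, $P>1$ and $1<Q\leq b-a$.
\end{proposition}

The special case $g=1$ of \eqref{eq:system} was met, and excluded, in
\cite[Section 4]{SZ2}.

\subsection{Proof of Proposition \ref{prop:system}}
For distinct $u,v\in\{a,b,c,d\}$ we write
\begin{equation*}
  uv+1=p^{\alpha_{uv}}q^{\beta_{uv}}.
\end{equation*}
Parts (ii) and (iii) of the following lemma are due to Szalay and Ziegler
\cite{SZ1}. We include the short proofs.

\begin{lemma}\label{lem:basic}
Let $u,v,w,z$ be the numbers $a,b,c,d$ in any order.
\begin{enumerate}
\item[(i)] Every common divisor of $uw+1$ and $vw+1$ divides $u-v$.
\item[(ii)] If $w>\max\{u,v\}$, then $\alpha_{uw}-\alpha_{vw}$ and
  $\beta_{uw}-\beta_{vw}$ are non-zero and have opposite signs.
\item[(iii)] The minimum of $\alpha_{uw},\alpha_{vw},\alpha_{uz},\alpha_{vz}$ is
  attained at least twice. The same holds with $\beta$ in place of $\alpha$.
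\end{enumerate}
\end{lemma}

\begin{proof}
A common divisor as in (i) divides $(u-v)w$ and is coprime to $w$, which proves
(i). If (ii) failed, then one of $uw+1$ and $vw+1$ would divide the other, and
hence $u-v$. This is impossible, because both exceed $w>|u-v|>0$.

For (iii), suppose by symmetry that $e:=\alpha_{uw}$ is smaller than the other
three exponents. Then $p^{e+1}$ divides $uz+1$ and $vz+1$, so it divides $u-v$ by
(i). It also divides $vw+1$, and therefore $uw+1=(vw+1)+(u-v)w$. This contradicts
the definition of $e$. The argument for $\beta$ is the same.
\end{proof}

Part (iii) applies to each of the three lists of indices
\begin{equation*}
  \mathcal C_1=(ac,bc,ad,bd),\qquad
  \mathcal C_2=(ab,ac,bd,cd),\qquad
  \mathcal C_3=(ab,bc,ad,cd).
\end{equation*}
The next lemma fixes the order of the exponents belonging to $d$.

\begin{lemma}\label{lem:middle}
After interchanging $p$ and $q$ if necessary, we have
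\begin{equation}\label{eq:order}
  \alpha_{bd}<\alpha_{ad}<\alpha_{cd}\quad\text{ and }\quad
  \beta_{bd}>\beta_{ad}>\beta_{cd}.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:basic}(ii), we can label $a,b,c$ as $x,y,z$ in such a way that
\begin{equation*}
  \alpha_{xd}<\alpha_{yd}<\alpha_{zd}\quad\text{ and }\quad
  \beta_{xd}>\beta_{yd}>\beta_{zd}.
\end{equation*}
By Lemma \ref{lem:basic}(i), we have $q^{\beta_{yd}}\mid x-y$ and
$p^{\alpha_{yd}}\mid z-y$. Hence
\begin{equation*}
  yd+1\leq|x-y|\,|z-y|.
\end{equation*}
Both factors on the right are less than $d$, so both exceed $y$. As $x$ and $z$
are positive, this forces $x>y$ and $z>y$. Thus $y=a$. Interchanging $p$ and $q$
interchanges $x$ and $z$, so we may assume that $x=b$ and $z=c$.
\end{proof}

From now on we assume \eqref{eq:order}, and we put
\begin{equation*}
  g:=p^{\alpha_{bd}}q^{\beta_{cd}},\qquad
  P:=p^{\alpha_{ad}-\alpha_{bd}}>1,\qquad
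  Q:=q^{\beta_{ad}-\beta_{cd}}>1.
\end{equation*}
Then $ad+1$, $bd+1$ and $cd+1$ have the form stated in \eqref{eq:system}. Since
$gQ$ divides both $ad+1$ and $bd+1$, Lemma \ref{lem:basic}(i) gives
\begin{equation}\label{eq:gQ}
  gQ\leq b-a.
\end{equation}
It remains to find the exponents of the other three numbers.

By Lemma \ref{lem:basic}(ii), we have $\alpha_{ac}\neq\alpha_{bc}$ and
$\beta_{ac}\neq\beta_{bc}$. Applying Lemma \ref{lem:basic}(iii) to
$\mathcal C_1$ and using \eqref{eq:order}, we therefore get
\begin{equation}\label{eq:mins}
  \min\{\alpha_{ac},\alpha_{bc}\}=\alpha_{bd}\quad\text{ and }\quad
  \min\{\beta_{ac},\beta_{bc}\}=\beta_{ad}.
\end{equation}

Next consider $\mathcal C_2$. Both $\beta_{ac}$ and $\beta_{bd}$ exceed
$\beta_{cd}$, so
\begin{equation}\label{eq:betaab}
  \beta_{ab}=\beta_{cd}.
\end{equation}
Similarly, $\alpha_{ac}\geq\alpha_{bd}$ and $\alpha_{cd}>\alpha_{bd}$ imply that
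$\alpha_{ab}\geq\alpha_{bd}$. Equality here would give $ab+1=g$ by
\eqref{eq:betaab}, contradicting \eqref{eq:gQ}. Thus $\alpha_{ab}>\alpha_{bd}$,
and the minimum along $\mathcal C_2$ can be attained twice only if
\begin{equation}\label{eq:alphaac}
  \alpha_{ac}=\alpha_{bd}.
\end{equation}
By \eqref{eq:mins} we now have $\alpha_{bc}>\alpha_{ac}$. Hence
$\beta_{bc}<\beta_{ac}$ by Lemma \ref{lem:basic}(ii), and \eqref{eq:mins} gives
\begin{equation}\label{eq:betabc}
  \beta_{ac}>\beta_{bc}=\beta_{ad}.
\end{equation}

Suppose that $\alpha_{ab}=\alpha_{bc}$. Then $bc+1=Q(ab+1)$ by \eqref{eq:betaab}
and \eqref{eq:betabc}, so that $Q\equiv1\bmod b$. This is impossible, as $1<Q<b$.
Hence $\alpha_{ab}\neq\alpha_{bc}$, and Lemma \ref{lem:basic}(iii) applied to
$\mathcal C_3$ yields
\begin{equation}\label{eq:alphaab}
  \min\{\alpha_{ab},\alpha_{bc}\}=\alpha_{ad}.
\end{equation}
The relations \eqref{eq:betaab}--\eqref{eq:alphaab} show that $ab+1$, $ac+1$ and
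$bc+1$ have the form stated in \eqref{eq:system}.\qed

\section{Proof of Theorem \ref{thm:two}}\label{sec:prooftwo}

If the product in Theorem \ref{thm:two} had at most two prime factors, then
$(a,b,c,d)$ would be $\{p,q\}$-Diophantine for some primes $p\neq q$. We may
therefore assume the conclusion of Proposition \ref{prop:system}, and we seek a
contradiction. Put $h:=ab$, and consider
\begin{align*}
  T_1&:=\frac{(ab+1)(cd+1)}{(ad+1)(bc+1)}=1+\frac{(c-a)(d-b)}{(ad+1)(bc+1)},\\
  T_2&:=\frac{(ac+1)(bd+1)}{(ad+1)(bc+1)}=1+\frac{(b-a)(d-c)}{(ad+1)(bc+1)}.
\end{align*}
Quotients of this kind go back to Stewart and Tijdeman \cite{ST}. In \cite{Z1},
$T_1$ and $T_2$ are estimated separately by linear forms in logarithms, whereas we
compare them with each other. The two numerators on the right are positive and
less than $cd$, and the denominator exceeds $abcd$. Hence
\begin{equation}\label{eq:close}
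  1<T_1<1+\frac1h\quad\text{ and }\quad 1<T_2<1+\frac1h.
\end{equation}
By \eqref{eq:system}, we can write
\begin{equation*}
  T_1=\frac{P_1P_3}{P_2Q^2}=\frac{p^i}{q^j},\qquad
  T_2=\frac{Q_1Q_2}{P^2P_2}=\frac{q^k}{p^l},
\end{equation*}
where $q^j=Q^2$ and $p^l=P^2P_2$. The integers $j$ and $l$ are positive, and by
\eqref{eq:close} so are $i$ and $k$. Thus $T_1$ and $T_2$ give approximations to
$\log p/\log q$ from opposite sides, and they cannot both be very good.

\begin{lemma}\label{lem:small}
We have
\begin{equation}\label{eq:window}
  Q\leq h-1,\qquad Q^2<p^i<Q^2+Q,
\end{equation}
and
\begin{equation}\label{eq:phi}
  \log p\,\log q<\varphi(h):=\frac{5\log(h+1)}h.
\end{equation}
Moreover, $i$ is odd and $i\geq3$.
\end{lemma}

\begin{proof}
We have $Q\leq b-a\leq h-1$, and \eqref{eq:close} gives
\begin{equation}\label{eq:gap}
  0<p^i-Q^2<\frac{Q^2}h<Q.
\end{equation}
This proves \eqref{eq:window}. In particular $p^i$ is not a square, so $i$ is odd.
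As $p^i-Q^2\geq1$, we also see from \eqref{eq:gap} that $Q^2>h$, and thus
$p^i>h+1$. On the other hand, $p$ divides $P$, which divides $ab+1=h+1$. Hence
$i\neq1$.

To prove \eqref{eq:phi}, observe that
\begin{equation*}
  l\log T_1+i\log T_2=(ik-jl)\log q.
\end{equation*}
By \eqref{eq:close}, the left-hand side is positive and less than $(i+l)/h$. The
integer $ik-jl$ is therefore at least $1$, and
\begin{equation}\label{eq:det}
  h\log p\,\log q<(i+l)\log p=\log\big(p^iP^2P_2\big).
\end{equation}
Here $p^i<h^2$ by \eqref{eq:window}, and $P\leq h+1$. Moreover,
\begin{equation*}
  P_2=\frac{bc+1}{ad+1}<\frac{bd+1}{ad+1}\leq b\leq h.
\end{equation*}
Thus $p^iP^2P_2<(h+1)^5$, and \eqref{eq:phi} follows from \eqref{eq:det}.
\end{proof}

The function $\varphi$ is decreasing, and
\begin{equation*}
  \varphi(21)<0.74<0.76<\log2\,\log3\leq\log p\,\log q.
\end{equation*}
Hence $h\leq20$. By \eqref{eq:window}, this gives $Q\leq19$ and $p^i<380$, and
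also $Q=\lfloor\sqrt{p^i}\rfloor$. The prime powers below $380$ with odd exponent
at least $3$ are the following.
\begin{equation*}
\begin{array}{c|ccccccc}
  p^i&8&27&32&125&128&243&343\\\hline
  Q&2&5&5&11&11&15&18\\
  p^i-Q^2&4&2&7&4&7&18&19
\end{array}
\end{equation*}
Only $27$, $125$ and $128$ satisfy $p^i-Q^2<Q$, which leaves two cases.

\subsection*{Case 1: $p^i=27$}
Here $p=3$ and $q=Q=5$, so that $h\geq6$. But
$\varphi(6)<1.63<1.76<\log3\,\log5$, contradicting \eqref{eq:phi}.

\subsection*{Case 2: $p^i\in\{125,128\}$}
Here $q=Q=11$, so that $h\geq12$. But $\varphi(12)<1.07<1.66<\log2\,\log11$,
again contradicting \eqref{eq:phi}.

\medskip
This proves Conjecture \ref{conj:SZ}, and so $s(2)\leq4$. The triple $(1,3,5)$ has
the shifted products $4$, $6$ and $16$. It is thus $\{2,3\}$-Diophantine, and
$s(2)=4$.\qed

\section{Optimality}\label{sec:sharp}

Let $A=B=\{2,4,\ldots,2^N\}$. The numbers $ab+1$ take only the $2N-1$ values
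$2^j+1$ with $2\leq j\leq2N$, so their rank is less than $2N$. Together with
Theorem \ref{thm:rank}, this shows that the least possible rank of the shifted
products of two $N$-element sets lies between $N/9$ and $2N$.

Let $A=B=\{1,\ldots,N\}$. Each number $ab+1$ is less than $(N+1)^2$, so it has at
most one prime factor greater than $N$. With $\pi$ denoting the prime counting
function, we get
\begin{equation*}
  \omega\Big(\prod_{a\in A}(ab+1)\Big)\leq\pi(N)+N<2N\quad\text{ for every }b\in B.
\end{equation*}
Hence, for a single $b$, the order of magnitude in Theorem \ref{thm:rank} cannot
be improved even if the rank is replaced by the number of prime factors. The
tuple $(1,\ldots,N)$ is $S$-Diophantine for the set $S$ of primes up to $N^2$, and
the prime number theorem then gives $s(k)\gg\sqrt{k\log k}$.

For $A=\{1,\ldots,N\}$ and $B=\{1,2\}$, at most $\pi(2N+1)=o(N)$ primes divide the
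numbers $ab+1$. The minimum in Corollary \ref{cor:omega} can therefore not be
replaced by the maximum.

Finally, the quadruple $(1,3,5,7)$ from \cite{Z2} has the shifted products $4$,
$6$, $8$, $16$, $22$ and $36$, whose prime factors are $2$, $3$ and $11$. Thus the
number three in Theorem \ref{thm:two} is best possible.

\end{document}
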